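# The Tate conjecture for varieties of generalized Kummer type in positive characteristic, and Tate classes on powers of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Tate conjecture, in every codimension, for all powers of varieties of generalized Kummer type over finitely generated fields of positive characteristic. For K3 surfaces over such fields we determine the geometric monodromy group and prove that antisymmetric Tate classes on the square are algebraic. We also show that the Hodge conjecture implies the Tate conjecture for all their powers. There is no ordinarity hypothesis and no restriction on the characteristic.

## 1. Introduction

Let $K$ be a finitely generated field of characteristic $p>0$, let $k$ be an algebraic closure, and fix $\ell\ne p$. Cohomology is taken over $k$, with coefficients in $\overline{\mathbb Q}_\ell$, which we identify with $\mathbb C$. A *Tate class* is a class fixed by an open subgroup of the Galois group. A class is *algebraic* (resp. *rational algebraic*) if it lies in the $\mathbb C$-span (resp. $\mathbb Q$-span) of cycle classes. The Tate conjecture says that Tate classes are algebraic. We freely replace $K$ by finite extensions.

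A *lift* of $Y/K$ is a smooth projective scheme with special fibre $Y_k$ over a complete discrete valuation ring $R$ of characteristic $0$, together with an isomorphism $\overline{\operatorname{Frac}R}\cong\mathbb C$. We say that $Y$ is of *generalized Kummer type* if the complex fibre of some lift is deformation equivalent to a generalized Kummer variety of dimension $2n\geq4$.

**Theorem A.** *If $Y/K$ is of generalized Kummer type, the Tate conjecture holds in every codimension for every power of $Y$.*

**Theorem B.** *Let $X/K$ be a K3 surface.*

1. *Suppose $X$ has finite height. Let $T$ be its primitive cohomology and $A$ its Kuga–Satake variety. The connected geometric monodromy group of $A$ is the derived group of the centralizer of $\operatorname{End}(A_k)$ in $\operatorname{GSpin}(T)$.*
2. *Every Tate class in $(\Lambda^2H^2(X))(2)\subset H^4(X^2)(2)$ is algebraic. The Tate conjecture holds for $X^2$ if the transcendental part of $H^2(X)(1)$ has no orthogonal irreducible constituent under the connected Galois monodromy group.*
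3. *If $\rho(X_k)\ge17$, the Tate conjecture holds for all powers of $X$.*
4. *Suppose that the Kuga–Satake correspondence of some lift is algebraic, and that the Tate conjecture holds for abelian varieties over finite fields. Then it holds for all powers of $X$. In particular, the Hodge conjecture implies the Tate conjecture for all powers of $X$.*

### Previous results

For generalized Kummer type over $\mathbb C$, the Hodge conjecture for all powers was recently proved by Floccari–Fu [FF1, FF2]; see also Wen–Wen [WW]. Theorem A uses the preprints [FF1, FF2]. In characteristic $p$, Fu–Huang–Li [FHL] study the supersingular case.

For K3 surfaces, the Tate conjecture for divisors is known [MP, KMP]. Over finite fields it is known for squares [IIK1], and for all powers of ordinary or, more generally, neat surfaces (Zarhin, Milne; see [IIK2, §5]).

For abelian varieties over finite fields, Li [Li] treats powers of fourfolds, and the preprint [OA1] gives the general case. Over finite fields, Theorem A can also be deduced from either of these and the complex results. Our proof uses neither.

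Over function fields, Jiang [J] proves a Mumford–Tate theorem for *ordinary* families in GSpin Shimura varieties, for odd $p$. This reduces the ordinary case of our problems to the Hodge conjecture. Broe–Jiang [BJ] prove the Tate conjecture for abelian fourfolds. Theorem A requires arbitrary powers of the fourfolds involved.

The main new case is therefore that of non-ordinary, non-isotrivial varieties. For these there is no canonical lift, and no Hodge cocharacter is available in the monodromy group.

We do not prove the Tate conjecture unconditionally for powers of every K3 surface: B(4) is conditional. An announced proof that the Kuga–Satake correspondence is always algebraic [OA2] has been withdrawn, and we do not use it.

### Method

Ito–Ito–Koshikawa [IIK2] control the endomorphisms of a K3 motive through its *isometries*, because isometries lift to quasi-automorphisms of the Kuga–Satake variety. They use this to transfer the positivity of the Rosati involution. We use it to transfer Zarhin's theorem on endomorphisms over function fields (Lemma 2.1 and §6). A similar lifting is used for de Rham–Betti classes in [KSV].

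Higher tensors need a new step. The failure of the monodromy algebra to be an ideal in its expected value is measured by a curvature tensor, to which Simons' holonomy theorem applies. The four-form that appears goes back to Cartan and Kostant [Ko]. The use of generic Frobenius elements goes back to Serre.

## 2. A rigidity theorem for orthogonal representations

Let $(T,q)$ be a nondegenerate complex quadratic space. Let $G\subset M\subset SO(T)$ be reductive groups with Lie algebras $\mathfrak g\subset\mathfrak m$, with $G$ connected. Consider two conditions.

**(I)** $(\Lambda T)^G=(\Lambda T)^M$.

**(W)** No nonzero weight of $G$ on $T$ is the midpoint of two distinct weights.

**Lemma 2.1.** *Assume (I). Then $\operatorname{End}_GT=\operatorname{End}_MT$. Also, $\mathfrak g$ and $\mathfrak m$ have the same submodules in an irreducible $\operatorname{Cl}(T)$-module $S$.*

*Proof.* Let $\beta\in O(T)$ commute with $G$, and lift it to $c\in\operatorname{Pin}(T)\subset\operatorname{Cl}(T)$. For $g\in G$, the element $g(c)$ is another lift, so $g(c)=\pm c$. By connectedness, $g(c)=c$. Since $\operatorname{Cl}(T)\cong\Lambda T$ equivariantly, $M$ fixes $c$ and hence commutes with $\beta$.

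These $\beta$ form a product of orthogonal, symplectic and general linear groups. The multiplicity spaces of $T$ are pairwise non-isomorphic irreducible representations of that product. So the $\beta$ span $\operatorname{End}_GT$ by Burnside's theorem.

Finally, $\operatorname{End}S$ is an equivariant quotient of $\operatorname{Cl}(T)$. Hence $\mathfrak g$ and $\mathfrak m$ have the same commutant in it. ∎

**Lemma 2.2.** *Under (W), each irreducible $G$-submodule of $T$ is minuscule or has a root as its highest weight.*

*Proof.* If it is not minuscule, its highest weight $\lambda$ satisfies $\langle\lambda,\alpha^\vee\rangle\ge2$ for some root $\alpha$. The weight $\lambda-\alpha$ is then the midpoint of the weights $\lambda$ and $\lambda-2\alpha$, so it is zero. ∎

**Theorem 2.3.** *Conditions (I) and (W) imply $[\mathfrak g,\mathfrak g]=[\mathfrak m,\mathfrak m]$.*

*Proof.* Replace $M$ by $M^0$ and pass to compact forms $G\subset M\subset SO(V)$, where $V$ is Euclidean and $V_{\mathbb C}=T$. Put
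$$P=\sum x_a\otimes x_a\in S^2\mathfrak m\subset S^2(\Lambda^2V),$$
where $(x_a)$ is an orthonormal basis of $\mathfrak g$. Let $b:S^2(\Lambda^2V)\to\Lambda^4V$ be the wedge product. Its kernel is the space of algebraic curvature tensors. The form $b(P)$ is $G$-invariant, hence $M$-invariant. So
$$R_x=xP-P\qquad(x\in M)$$
is a curvature tensor with values in $\mathfrak m$.

*Step 1: it suffices to show that every $R_x$ vanishes.* In that case $\mathfrak g$ is an ideal of $\mathfrak m$. The complementary ideal commutes with $G$, so it is central by Lemma 2.1.

*Step 2: reduction to irreducible $V$.* Write $V=\bigoplus V_i$ as an orthogonal sum of irreducible $M$-modules. Each $V_i$ inherits (I) and (W). Let $\mathfrak g_i\subset\mathfrak m_i$ be the images in $\mathfrak{so}(V_i)$.

For $i\neq j$, the component of $R_x$ in $\Lambda^2V_i\otimes\Lambda^2V_j$ is, up to a nonzero factor, a component of $b(R_x)$. So it vanishes. The other components are $xP_i-P_i$, where $P_i\in S^2\mathfrak m_i$ is $G$-invariant. The irreducible case gives $\mathfrak g_i\supset[\mathfrak m_i,\mathfrak m_i]$. Hence $P_i$ is $M$-invariant and $R_x=0$.

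*Step 3: irreducible $V$.* Suppose some $R_x\ne0$. Its average over $M$ is zero, so it is not $M$-invariant. Simons' theorem [Si] states that if a compact connected irreducible group is not transitive on the unit sphere, then every curvature tensor with values in its Lie algebra is invariant. Thus $M$ is transitive on the sphere. We show that $\mathfrak g\supset[\mathfrak m,\mathfrak m]$ for each group in the Montgomery–Samelson–Borel list of transitive groups.

*(a) $\dim V\le4$.* Here $[\mathfrak m,\mathfrak m]$ is $0$, $\mathfrak{so}(3)$, $\mathfrak{su}(2)$ or $\mathfrak{so}(4)$. A subalgebra of $\mathfrak m$ not containing it has a larger commutant, contrary to Lemma 2.1.

*(b) $M=SO(n)$, $n\ge5$.* There is no invariant four-form, so $b(P)=0$. Cartan's construction makes $\mathfrak g\oplus V$ a compact symmetric pair with $[V,V]=\mathfrak g$. The associated simply connected symmetric space has real cohomology $(\Lambda V)^G$, which is that of a sphere. By Wolf [W, Theorem 1], it is a sphere or $SU(3)/SO(3)$. In the first case $\mathfrak g=\mathfrak m$. In the second the weights are $0,\pm\alpha,\pm2\alpha$, contrary to (W).

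*(c) $M=SU(n)$ or $U(n)$ with $n\ge3$; or $M=Sp(n)Z$ with $n\ge2$ and $Z=1$, $U(1)$ or $Sp(1)$.* Let $E$ be the standard representation, so that $T=E\oplus E^*$ or $T=E\otimes\mathbb C^2$. As a module for $\mathfrak{su}(n)$ or $\mathfrak{sp}(n)$, we have $S\cong\Lambda E$. By Lemma 2.1, $\mathfrak g$ is irreducible on every $\Lambda^jE$ in the unitary case. In the symplectic case its projection to $\mathfrak{sp}(n)$ is irreducible on the primitive part of $\Lambda^jE$ for $j\leq n$.

A Borel subalgebra of $\mathfrak g_{\mathbb C}$ therefore stabilizes at most one subspace of $E$ of each dimension (at most one isotropic subspace in the symplectic case). Let $h$ be the sum of the positive coroots. Suppose an eigenspace $E_a$ of $h$, with $a\ge0$, contains independent weight vectors $w_1,w_2$. Then $E_{>a}+\mathbb Cw_1$ and $E_{>a}+\mathbb Cw_2$ are two such subspaces, which is impossible.

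So the eigenvalues of $h$ are simple. They have the same parity, because $E$ is irreducible. Hence the principal $\mathfrak{sl}_2$ is irreducible on $E$. By the classification of such representations [Ka, 11.6], the image of $[\mathfrak g,\mathfrak g]_{\mathbb C}$ is one of the following: $\mathfrak{sl}(E)$, $\mathfrak{sp}(E)$, $\mathfrak{so}(E)$ in odd dimension, $\mathfrak g_2$ in dimension $7$, or an irreducible $\mathfrak{sl}_2$.

In the unitary case, suppose the image is not $\mathfrak{sl}(E)$. If $n$ is even, it preserves a symplectic form and $\Lambda^2E$ is reducible, a contradiction. If $n$ is odd, $E$ has weights $\chi$ and $\chi\pm\alpha$, where $\chi$ is the character of the centre of $\mathfrak g$. By (W), $\chi=0$. Then $E\cong E^*$ for $G$ but not for $M$, contrary to Lemma 2.1.

In the symplectic case, an irreducible $\mathfrak{sl}_2$ gives four weights of $T$ in arithmetic progression, contrary to (W). So $\mathfrak g$ surjects onto $\mathfrak{sp}(n)$, and contains it because $\dim Z\le3$. If $Z=Sp(1)$, the irreducibility of $T$ then forces $\mathfrak g=\mathfrak m$.

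*(d) $M=G_2$ on $\mathbb R^7$.* The only proper irreducible subalgebra is the principal $\mathfrak{sl}_2$, which violates (W).

*(e) $M=\operatorname{Spin}(7)$ on $\mathbb R^8$.* Here $S=\mathbf 8\oplus\mathbf 7\oplus\mathbf 1$, so $\mathfrak g$ is irreducible on $\mathbf 7$. A proper subalgebra with this property lies in $\mathfrak g_2$. It then fixes a vector of $V$, which is impossible.

*(f) $M=\operatorname{Spin}(9)$ on $\mathbb R^{16}$.* Here $S=\mathbf{44}\oplus\mathbf{84}\oplus\mathbf{128}$, with $\mathbf{44}=S^2_0\mathbb C^9$. So $\mathfrak g$ is irreducible on $\mathbf{44}$, hence on $\mathbb C^9$. The proper irreducible subalgebras of $\mathfrak{so}_9$ are the principal $\mathfrak{sl}_2$ and $\mathfrak{so}_3\oplus\mathfrak{so}_3$. Neither is irreducible on $\mathbf{44}$: the highest constituents have dimensions $17$ and $25$. ∎

## 3. Monodromy of Kuga–Satake pairs

A *Kuga–Satake pair* $(A,T)$ consists of an abelian variety $A/K$ and a subspace $T\subset\operatorname{End}H$, where $H=H^1(A)$, such that:

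* $v^2=q(v)$ for all $v\in T$, for a nondegenerate quadratic form $q$;
* $H$ is a free $\operatorname{Cl}(T)$-module;
* the Galois group acts on $H$ through $\operatorname{GSpin}(T)$.

Enlarge $K$ so that the Zariski closure of the Galois image is connected. Let $G$ be its product with the scalars, and let $G'$ be the derived group of $G$. By the theorems of Tate, Zarhin and Mori (see [Z]), $G$ is reductive and
$$\operatorname{End}_GH=\operatorname{End}(A_k)\otimes\mathbb C.$$
By [D1, 1.3.9], $G'$ is the connected geometric monodromy group.

Let $L\supset G$ be the centralizer of $\operatorname{End}(A_k)$ in $\operatorname{GSpin}(T)$. Write $\bar G,\bar L$ for the images in $SO(T)$. Since $\operatorname{Cl}(T)\subset\operatorname{End}H$, the groups $\bar G\subset\bar L$ satisfy (I).

Let $\pi\in(\operatorname{End}H)^{\otimes2}$ be the orthogonal projector onto $T$ for the trace form. Then $L$ is the stabilizer in $GL(H)$ of $\pi$ and the endomorphisms of $A_k$. Indeed, an element of this stabilizer commutes with $\operatorname{End}_{\operatorname{GSpin}}H$, so it lies in $\operatorname{Cl}^+(T)$, and it normalizes $T$.

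Choose a Euclidean form $V$ of $T$ stable under a maximal compact subgroup of $G$. Give $H$ a $\operatorname{Pin}(V)$-invariant Hermitian product. Then $\pi$ is self-adjoint and $\operatorname{End}_GH$ is stable under adjoints. We use the following form of Tannaka duality [Sc].

**Fact 3.1.** *Let $\mathcal F$ be a family of tensors in the spaces $(\operatorname{End}H)^{\otimes a}$, whose span is stable under adjoints. Its stabilizer in $GL(H)$ is reductive. The invariants of this stabilizer are spanned by the tensors obtained from $\mathcal F$ and $\mathrm{id}_H$ by tensor products, permutations of indices and contractions.*

In particular, $L$ is reductive.

Spread $A$ out over a smooth model of $K$, and let $\gamma$ be the Frobenius at a point with values in a finite field. Conjugate its image into a maximal torus of $\bar G$. For each character $\chi$ of that torus, $\chi(\gamma)$ is an algebraic number of uniformly bounded degree. It has absolute value $1$ at every place not above $p$. By Kronecker's theorem, it is a root of unity if and only if all its $p$-adic valuations vanish.

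Given finitely many nontrivial $\chi$, we can choose $\gamma$ so that no $\chi(\gamma)$ is a root of unity. Indeed, the possible orders are bounded, so failure is a proper closed condition, and Frobenius elements are Zariski dense by Chebotarev's theorem. We call such a $\gamma$ *generic*.

Consider the following condition, allowing the model to be shrunk.

**(F)** For every $\gamma$, the eigenvalues on $T$ that are not roots of unity are conjugate over $\mathbb Q$.

**Lemma 3.2.** *Condition (F) implies (W).*

*Proof.* Take $\gamma$ generic for the nonzero weights and the nonzero differences of weights. Send $\chi$ to the vector $(v(\chi(\gamma)))_{v\mid p}$, indexed by the $p$-adic places of the splitting field. This map is additive and injective on the weights. By (F), the nonzero weights go to a sphere of positive radius centred at $0$. A point of a sphere is not the midpoint of two distinct points of the closed ball. ∎

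**Theorem 3.3.** *Under (F), we have $L=G'\cdot Z(L)$. Moreover, $Z(L)$ acts trivially on the zero weight space $T_0$.*

*Proof.* Theorem 2.3 shows that $G'$ is the derived group of $L^0$. So every $x\in L$ normalizes $G'$. It also centralizes $Z(G)\subset\operatorname{End}_GH$. After multiplying $x$ by an element of $G'$, we may assume that it normalizes a Borel subgroup of $G$ and a maximal torus in it. Let $\theta$ be the induced diagram automorphism.

Let $\xi$ be a regular dominant cocharacter that is orthogonal to no nonzero weight of $T$. Decompose $T=U\oplus T_0\oplus U^-$ according to the sign of $\xi$. Let $H^U$ be the subspace of $H$ killed by $U$. Then
$$H=\Lambda U^-\otimes H^U.$$
The torus lies in $\operatorname{GSpin}(U\oplus U^-)$, so it acts on $H^U$ by a single character. All other weights of $H$ are smaller on $\xi$. Every nonzero vector of $H^U$ is therefore a highest weight vector.

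The element $x$ preserves every $G$-submodule of $H$, and hence every line in $H^U$. So it is scalar on $H^U$. The annihilator of $H^U$ in $T$ is $U$, so $xUx^{-1}=U$. For $v\in T_0$, the vector $xvx^{-1}-v\in T_0$ kills $H^U$, so it vanishes. Varying $\xi$, we obtain:

$(*)$ $x$ is trivial on $T_0$, and there is no weight $\lambda$ of $T$ and dominant $\xi$ with $\langle\lambda,\xi\rangle>0>\langle\theta\lambda,\xi\rangle$.

Suppose $\theta$ moves a simple root of a simple factor $G_1$. Choose an irreducible $W\subset T$ on which $G_1$ acts nontrivially. By Lemma 2.1, $x$ preserves $W$, so $\theta$ fixes its highest weight.

If that weight is a root, then $\theta$ is a nontrivial diagram automorphism of $G_1$. So $G_1$ is simply laced and $W$ is its adjoint representation. On the zero weight space of $W$, the element $x$ acts by a multiple of $\theta$, which is not scalar. This contradicts $(*)$.

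Otherwise $W$ is minuscule, by Lemma 2.2. Each of the possible cases contradicts $(*)$.

* If $\theta G_1=G_2\ne G_1$, take $\xi$ regular dominant in $G_2$. Take $\lambda$ highest on $G_2$ and lowest on $G_1$.
* If $\theta G_1=G_1$ has type $D_n$, it acts through a vector representation, with $\theta e_n=-e_n$. Take $\lambda|_{G_1}=e_n$ and $\xi=(1,\dots,1)$.
* Otherwise $G_1$ has type $A_{2n-1}$, $n\ge2$, and acts through $\Lambda^n$. Take $\lambda|_{G_1}=\sum_{i\in J}e_i$ with $1,2n\in J$, and $\xi=\omega_1^\vee$.

So $\theta=1$. After a further modification by $G'$, the element $x$ centralizes $G$. It then lies in $\operatorname{End}_GH$, so it is central in $L$. The last assertion is $(*)$ for $x\in Z(L)$. ∎

## 4. The Tate conjecture for algebraic pairs

A polarization identifies $(\operatorname{End}H)^{\otimes a}$ with a summand of $H^{2a}(A^{2a})(a)$. By the Lefschetz standard conjecture for abelian varieties (Lieberman), the operations of Fact 3.1 preserve rational algebraic classes. Call $(A,T)$ *algebraic* if $\pi$ is rational algebraic. We assume this throughout the section.

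Consider the $\mathbb Q$-span of the tensors generated by $\pi$ and $\operatorname{End}(A_k)$. It spans the $L$-invariants over $\mathbb C$. The trace pairing is nondegenerate on those invariants, and it is rational on the $\mathbb Q$-span, being given by intersection numbers. So this span is a $\mathbb Q$-structure on the invariants.

We obtain $\mathbb Q$-structures on all spaces of $L$-maps between tensor powers of $\operatorname{End}H$, compatible with composition and tensor product. Call a submodule *rational* if it is the image of a rational idempotent. By semisimplicity, kernels and images of rational maps are rational.

The module $T$ is rational, and so is $\operatorname{Lie}G'$ once (F) is known. Indeed, by Theorem 3.3, $\operatorname{Lie}G'$ is the derived algebra of the commutant of $\operatorname{End}(A_k)$ in $[T,T]$.

*Slopes* are the valuations of the eigenvalues of $\gamma$ at a chosen $p$-adic place. We normalize so that the cardinality of the finite field has valuation $1$. Write $\sigma(N)$ for the sum of the positive slopes on $N$, with multiplicity.

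**Lemma 4.1.** *Let $N$ be rational. Then $\sigma(N)$ is an integer, and it is positive if some eigenvalue on $N$ is not a root of unity. Condition (F) holds. The nonzero slopes on $T$, if any, are $\pm1/h$, each with multiplicity $h$, for some integer $h\geq1$.*

*Proof.* We may assume that the cycles defining $\pi$ and the endomorphisms extend over the model. The idempotent defining $N$ then specializes to an algebraic correspondence $e$. By Katz–Messing [KM, Theorem 2], the traces of $e^i\gamma^j$ are rational and agree in $\ell$-adic and crystalline cohomology.

So $\gamma$ has rational characteristic polynomial on $N$. For each irreducible factor $f$, the $f$-primary part of $N$ has the same eigenvalues as a sub-$F$-isocrystal, namely the generalized kernel of $e-1$ and $f(\gamma)$. By Dieudonné–Manin, each slope of this part times its multiplicity is an integer. If $f$ is not cyclotomic, it has a positive slope, because its roots are stable under inversion. This proves the first assertion.

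Write the eigenvalues on $T$ as $\alpha_i^{\pm1}$, with an extra $1$ in odd dimension. The eigenvalues on $H$ are $c\prod_{i\in J}\alpha_i$, for a constant $c$ and all subsets $J$. Their slopes lie in $[0,1]$, so $\sigma(T)\le1$. Hence at most one factor $f$ is non-cyclotomic, and at most one slope is positive. ∎

Write $T=T^G\oplus T_1$. By Lemma 2.1, $G$ and $L$ have the same isotypic decomposition on $T$.

**Lemma 4.2.** *The irreducible constituents $W$ of $T_1$ have the same dimension, the same multiplicity, and the same value of $\dim\operatorname{End}_{G'}(W\otimes W^*)$. Either all or none of them are self-dual.*

*Proof.* For generic $\gamma$, each nonzero rational summand of $T_1$ contributes at least $1$ to $\sigma(T)\le1$. So the rational form of $\operatorname{End}_LT_1$ is a division algebra. Therefore $\operatorname{Aut}(\mathbb C)$, acting through the $\mathbb Q$-structures, permutes the isotypic projectors transitively. It preserves the listed invariants, computed for $L$. They agree with those stated, by Lemma 2.1 and Theorem 3.3. ∎

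Put $H_0=H^{G'}$. By the Lang–Néron theorem, $H_0=H^1(A_0)$ for an abelian variety $A_0$ defined over a finite field, which becomes an isogeny factor of $A$ over $k$.

**Proposition 4.3.** *Suppose $\dim T\le21$. If $z\in L$ acts on $H_0$ as some element of $G$ does, then $z\in G$.*

*Proof.* By Theorem 3.3, after multiplying by $G'$ and $Z(G)^0$, we may assume that $z$ is central and trivial on $H_0$. If $G'=1$, then $z=1$. So assume $G'\ne1$.

The element $z$ acts by a scalar on each isotypic component of $T$. As $G$ contains the scalars, it suffices to find an element of $G$ with the same action on $T$.

**Self-dual constituents.** Here $G$ acts on $T$ through $G'$. By Theorem 3.3, $z$ is trivial on the constituents having a zero weight. The other constituents $W_1,\dots,W_r$ are minuscule, and $z$ acts on them by signs $c_i$.

Let $\varepsilon_i$ be their central characters on the simply connected cover of $G'$. By duality over $\mathbb F_2$, it suffices to show that $\prod_{i\in J}\varepsilon_i=1$ implies $\prod_{i\in J}c_i=1$.

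A minuscule representation of a simple group is determined by its central character. So, for each simple factor, cancelling isomorphic pairs in $\bigotimes_{i\in J}W_i$ leaves either nothing or the product of the vector and the two half-spin representations of $D_{2j}$. That product has an invariant, given by Clifford multiplication. Hence $\bigotimes_{i\in J}W_i\subset\Lambda T$ contains a nonzero $G$-invariant. By (I), $z$ fixes it, as required.

**Non-self-dual constituents.** These are minuscule, by Lemma 2.2. Write
$$T_1=\bigoplus_{i=1}^r(W_i\oplus W_i^*)^m,\qquad \dim W_i=n\ge2,\qquad rmn\le10.$$
Let $z$ act on $W_i$ by $c_i$. For $U=\bigoplus(W_i^*)^m$ we have $H=\Lambda(\bigoplus W_i^m)\otimes H^U$, and $G'$ is trivial on $H^U$. Since $z$ is trivial on $H_0$, it fixes the $G'$-invariants of $\Lambda(\bigoplus W_i)$. In particular, $c_i^n=1$. We distinguish four cases.

*(i) Each $W_i$ is a standard representation of $SL_n$ or $Sp_n$.* Exchange $W_i$ and $W_i^*$ where necessary, so that those belonging to the same simple factor are $G'$-isomorphic. For two such, the invariant in $\Lambda^{n-1}W_i\otimes W_j$ gives $c_i=c_j$. For $Sp_n$, the invariant in $\Lambda^2W_i$ gives $c_i^2=1$. So $z$ acts as a central element of $G'$.

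*(ii) $r=1$ and $Z(G)^0$ acts nontrivially on $T$.* Then $Z(G)^0$ induces every scalar on $W_1$, and we are done.

*(iii) $r=1$, and neither (i) nor (ii) holds.* Then $W=W_1$ is minuscule and not self-dual for $G'$, and has dimension at most $10$. So it is $\Lambda^2\mathbb C^5$, or one of the products
$$\mathbf 2\otimes\mathbf 3,\qquad \mathbf 2\otimes\mathbf 5,\qquad \mathbf 2\otimes\mathbf 4,\qquad \mathbf 3\otimes\mathbf 3$$
of standard representations of special linear groups. For the first two products, $G'$ induces all $n$-th roots of unity.

For $\mathbf 2\otimes\mathbf 4$, the self-dual module $S^2\mathbf 2\otimes\Lambda^2\mathbf 4$ occurs in $\Lambda^2W$, hence in $\Lambda^6W$. This gives a $G$-invariant in $\Lambda^2W^*\otimes\Lambda^6W\subset\Lambda T$. So $c_1^4=1$ by (I), which suffices.

For $\mathbf 3\otimes\mathbf 3$, the module $\mathrm{Ad}\otimes\mathrm{Ad}$ occurs in $\Lambda^3W$ and $\Lambda^6W$. In the same way $c_1^3=1$, which suffices.

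The case $\Lambda^2\mathbb C^5$ does not occur. For generic $\gamma$, write $h$ times the slope cocharacter as $a_1\ge\dots\ge a_5$, with $\sum a_i=0$. It is nonzero, and $a_i+a_j\in\{0,\pm1\}$ for $i\neq j$. So the $a_i$ are integers, and $(a_i)=(1,0,0,0,-1)$. Counting weights gives $h=6$ and $\sigma(\operatorname{Lie}G')=8/6$. This contradicts Lemma 4.1.

*(iv) $r\ge2$, and (i) does not hold.* We show that this case does not occur either. Since $n\le5$, Lemma 4.2 forces $r=2$, $m=1$, and both $W_i$ of type $\mathbf 2\otimes\mathbf 2$. The character $\det W_1$ is nontrivial, because $W_1$ is not self-dual.

Choose $\gamma$ generic for the roots and for $\det W_1$, and choose a place at which $\det W_1$ has nonzero slope. Up to sign, the possibilities for $W_i$ are:

| $h\cdot$ slopes on $W_i$ | contribution to $h$ | bound for contribution to $h\,\sigma(\operatorname{Lie}G')$ |
|---|---|---|
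| $0,0,0,0$ | 0 | 0 |
| $1,0,0,-1$ | 2 | 2 |
| $1,1,-1,-1$ | 4 | 2 |
| $1,1,0,0$ | 2 | 1 |
| $1,1,1,1$ | 4 | 0 |

The module $W_1$ is in one of the last two rows, so $\sigma(\operatorname{Lie}G')<1$. But this number is a positive integer by Lemma 4.1. ∎

**Proposition 4.4.** *If $\dim T\le6$, then $L=G$.*

*Proof.* If $Z(G)^0$ is trivial on $T$, then $G$ acts on $H_0$ by scalars. So does $L$, and Proposition 4.3 applies. If $Z(G)^0$ is nontrivial on $T$ and $G'\ne1$, then the constituents are not self-dual and $r=1$. The argument of case (ii) then applies to every $z\in Z(L)$.

Now let $G'=1$. Then $L$ acts by a scalar on each weight space of $T$, and trivially on $T_0$. Let $\pm\lambda_1,\dots,\pm\lambda_d$ be the distinct nonzero weights, where $d\le3$. If the $\lambda_i$ are independent, then $\bar G=\mathbb G_m^d=\bar L$.

Suppose they are dependent. Since $A$ is isogenous to $A_0$, a Frobenius element generates a dense subgroup of $\bar G$. Through its eigenvalues, $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on the character lattice of $\bar G$. By (F), it is transitive on the $2d$ nonzero weights.

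Rank one would force $d=1$. So the rank is two and $d=3$. The finite group acting has an orbit of size six, hence an element $\tau$ of order three, and $1+\tau+\tau^2=0$. After changing signs, $\lambda_1+\lambda_2+\lambda_3=0$, so $\bar G=\{t_1t_2t_3=1\}$. The wedge of the three weight vectors is $G$-invariant, hence $L$-invariant by (I). So $\bar L=\bar G$. ∎

**Theorem 4.5.** *Let $(A,T)$ be an algebraic Kuga–Satake pair. The Tate conjecture holds for all powers of $A$ if either*

1. *$\dim T\le6$, or*
2. *$\dim T\le21$ and the Tate conjecture holds for all powers of $A_0$.*

*Proof.* Each $H^{2i}(A^N)(i)$ is an algebraic summand of a sum of copies of $(\operatorname{End}H)^{\otimes i}$. So it suffices to treat the $G$-invariants of these spaces.

In case 1, $G=L$ is the stabilizer of the algebraic tensors $\pi$ and $\operatorname{End}(A_k)$. Apply Fact 3.1.

In case 2, add the $G$-invariants of all $(\operatorname{End}H_0)^{\otimes a}$. They are algebraic by hypothesis and stable under adjoints. They cut out the image of $G$ in $GL(H_0)$, since that image is reductive and contains the scalars. By Proposition 4.3, the stabilizer of the enlarged family is $G$. Apply Fact 3.1 again. ∎

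## 5. Proofs of Theorems A, B(1), B(3) and B(4)

**Pairs from lifts.** Let $Y$ be a K3 surface or a variety of generalized Kummer type, with a lift. Let $P$ be the transcendental or primitive part of $H^2(Y_{\mathbb C},\mathbb Q(1))$. Let $A_{\mathbb C}$ be the Kuga–Satake variety with $H^1=\operatorname{Cl}(P)$, and let $\kappa:P\to\operatorname{End}H^1$ be left multiplication. On writing $\operatorname{Cl}\cong\operatorname{Cl}^+\oplus\operatorname{Cl}^+$, the matrix entries of $\kappa$ are rational multiples of the usual Kuga–Satake map.

Suppose that $\kappa$ and the dual form $q^{-1}\in P\otimes P$ are algebraic. Then so is $\pi$, which is a rational multiple of $(\kappa\otimes\kappa)(q^{-1})$.

After extending $R$, the abelian variety, its endomorphisms and these cycles are defined over $\operatorname{Frac}R$. The Galois group normalizes $\kappa(P)\otimes\mathbb C$. It also commutes with $\operatorname{End}_{\operatorname{GSpin}}H^1$, which is spanned by endomorphisms. So it acts through $\operatorname{GSpin}$.

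Inertia is trivial on $P\otimes\mathbb C$. It therefore acts on $H^1$ by scalars, which are $\pm1$ because of the polarization. By Néron–Ogg–Shafarevich, the abelian variety has potentially good reduction. Specialize it, together with the cycles, to $k$. The results are defined over a finite extension of $K$, whose Galois group acts through $\operatorname{GSpin}$ by the same argument. We obtain an algebraic pair $(A,T)$ with $\dim T=\dim P$.

**Proof of Theorem A.** Take $P$ to be the primitive part, which has dimension $6$. We use three results on $Y_{\mathbb C}$.

* The Kuga–Satake correspondence is algebraic (Voisin [V, Theorem 0.5]).
* The intermediate Jacobian $J=J^3(Y_{\mathbb C})$ is an isogeny factor of $A_{\mathbb C}$ (O'Grady [OG]). The Abel–Jacobi map onto $J$ is surjective on algebraically trivial cycles (Markman [Ma]).
* The Hodge conjecture holds for all powers of $Y_{\mathbb C}$ ([FF1] for even $n$, [FF2] for odd $n$).

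The first and third give an algebraic pair $(A,T)$. By Theorem 4.5(1), all powers of $A$ satisfy the Tate conjecture.

The second gives an algebraic isomorphism $u:H^1(J)(-1)\to H^3(Y_{\mathbb C})$. Composing $u$ with its transpose and Lefschetz isomorphisms gives an algebraic automorphism of $H^3$. By Cayley–Hamilton, $u^{-1}$ is also algebraic.

The Hodge structure on $H^*(Y_{\mathbb C})$ is defined through the Looijenga–Lunts–Verbitsky action of $\operatorname{Spin}(H^2)$, and $H^3$ is the faithful spin representation. So every $H^i(Y_{\mathbb C})$ is a Hodge summand of a sum of twists of tensor powers of $H^3$. By the third result, the inclusions and projections are algebraic.

It follows that the cohomology of $Y_{\mathbb C}^N$ is an algebraic summand of a sum of twists of cohomology groups of powers of $A_{\mathbb C}$. This property specializes to $Y^N$ and $A$, and Theorem A follows. ∎

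**Proof of B(1).** The integral Kuga–Satake construction [MP; KMP; IIK1, §§4–5] gives a pair $(A,T)$, where $T$ is the primitive part of $H^2(X)(1)$. Shrink the model so that all fibres have finite height. The transcendental Frobenius polynomial of each fibre is then a power of an irreducible polynomial [IIK2, Proposition 2.4]. This is condition (F), and Theorem 3.3 applies. ∎

**Proof of B(4).** Take $P$ to be the transcendental part of the lift, so $\dim P\le21$. Up to sign, $q^{-1}$ is the transcendental component of the diagonal, so it is algebraic. Now $H^2(X)(1)$ is the sum of a space of divisor classes and the algebraic summand $T$ of $\operatorname{End}H$. Apply Theorem 4.5(2).

For the last sentence of B(4), lifts exist by Deligne [D2]. The Hodge conjecture gives the first hypothesis directly, and the second by Milne [Mi]. ∎

**Proof of B(3).** If $X$ is supersingular, its cohomology is algebraic. Otherwise $X$ lifts with its whole Picard group [LM, Corollary 4.2]. The transcendental space $P$ of such a lift has signature $(2,b)$ with $b\le3$.

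Floccari [Fl, Theorem 5.11] proves that $\kappa$ is algebraic whenever $P$ embeds in $\mathbb U^3\oplus\langle-m\rangle$, where $\mathbb U$ is the rational hyperbolic plane and $m>0$. To find such an embedding, enlarge $P$ to signature $(2,3)$. It is then isotropic by Meyer's theorem, so it has the form $\mathbb U\oplus\langle-m\rangle\oplus P_2$ with $\dim P_2=2$. Finally, $P_2\oplus(-P_2)\cong\mathbb U^2$. Conclude as for B(4), using Theorem 4.5(1). ∎

## 6. Proof of Theorem B(2)

We may assume that $X$ has finite height. Choose a primitive polarization, and let $(A,T)$ be as in the proof of B(1). We make isometries algebraic by lifting the two factors of $X\times X$ differently. The use of prime-to-$p$ isogenies is in the spirit of Yang [Y].

Let $\mathbf G$ be the GSpin group of the primitive K3 lattice. We recall from [IIK1, §§4–5] that there is a tower $Z=\varprojlim Z_U$ of $\mathbb Z_{(p)}$-schemes, indexed by small compact open subgroups $U\subset\mathbf G(\mathbb A_f^p)$, with the following properties.

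* The transition maps are finite étale, and $\mathbf G(\mathbb A_f^p)$ acts on $Z$ with $Z/U=Z_U$.
* The Kuga–Satake abelian scheme defines an equivariant map to the prime-to-$p$ Siegel tower. This map is finite at each level.
* The polarized surface $X_k$ gives a point $x\in Z(k)$. The period map is étale, so it identifies deformations of $x$ with polarized deformations of $X_k$. It is compatible with primitive $\ell$-adic cohomology and with Hodge structures.

The fibre through $x$ of the map to the Siegel tower is finite. Indeed, a small $U$ acts freely on that tower, so this fibre injects into a fibre at level $U$.

Choose a closed point $s$ of the model of $K$ at which the surface has finite height. Kisin's $\mathbb Q$-group $I_s\subset(\operatorname{End}(A_{\bar s})\otimes\mathbb Q)^\times$ acts through $\mathbf G$ at all primes different from $p$. Over $\mathbb Q_\ell$, it is the centralizer in $\operatorname{GSpin}$ of a sufficiently divisible power of Frobenius [IIK1, Corollary 9.9; IIK2, Theorem 3.4]. Put
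$$I=I_s\cap(\operatorname{End}(A_k)\otimes\mathbb Q)^\times.$$
By Zarhin's theorem, $I_{\mathbb C}$ is the centralizer of $G$ in $\operatorname{GSpin}(T)$. Its Lie algebra therefore maps onto $(\Lambda^2T)^G$.

Let $\Gamma\subset I^0(\mathbb Q)$ be the subgroup of prime-to-$p$ quasi-isogenies. It is Zariski dense in $I^0$. To see this, use unirationality to choose a dominant rational map $\varphi$ from an affine space to $I^0$, defined at a rational point $t_0$. The elements $\varphi(t_0)^{-1}\varphi(t)$, for rational $t$ that are $p$-adically close to $t_0$, lie in $\Gamma$ and are dense.

The level structure of $x$ transports $\beta\in\Gamma$ to an element $g_\beta\in\mathbf G(\mathbb A_f^p)$, which fixes the image of $x$ in the Siegel tower. Since the fibre is finite, there is a subgroup $\Gamma'$ of finite index with $xg_\beta=x$ for all $\beta\in\Gamma'$. This subgroup is still dense in $I^0$.

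Choose a polarized lift $X_1$ of $X$, with corresponding point $\tilde x\in Z(R)$. For $\beta\in\Gamma'$, the point $\tilde xg_\beta$ also lifts $x$, so it defines a second lift $X_2$. By construction, $\beta$ lifts to a quasi-isogeny between the two Kuga–Satake schemes.

Conjugation by this quasi-isogeny identifies the two primitive subspaces, as can be checked $\ell$-adically. It preserves $q(v)=v^2$. Together with the polarizations, it gives a rational Hodge isometry between $H^2(X_{1,\mathbb C})$ and $H^2(X_{2,\mathbb C})$. Such an isometry is algebraic by Buskin [Bu]. Specializing the cycle shows that the action of $\beta$ on $T$ is algebraic on $X^2$.

By density, the space of algebraic classes in $\operatorname{End}T$ contains the image of $I^0$. It therefore contains its Lie algebra $(\Lambda^2T)^G$. The Tate conjecture for divisors on $X$ accounts for the remaining Tate classes in $\Lambda^2H^2(X)$. This proves the first assertion.

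Finally, suppose that no transcendental constituent is orthogonal. As an algebra with involution, the commutant of $G$ in the transcendental part is then a product of factors of two kinds: $M_m$ with a symplectic involution, and $M_m\times M_m^{\mathrm{op}}$ with the exchange involution. Each factor is generated by its skew elements, so the whole commutant is algebraic. All other Tate classes on $X^2$ are generated by divisors. ∎
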